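\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\ave}[1]{\left\langle #1\right\rangle}
\newcommand{\braket}[2]{\langle #1|#2\rangle}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Quantum localization and a logarithmic law below the cantori border}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all odd-odd eigenstates of the nearly circular stadium
billiard are localized in angular momentum from the perturbative border up
to the cantori border, apart from a logarithmic factor. Each state consists
of separated peaks whose limiting statistics we find exactly. The mean peak
is a Lorentzian. Its width is not of order $k\epsilon$, as expected so far,
but of order $k\epsilon\ln(k\epsilon)$, where $k$ is the wavenumber and
$\epsilon$ the deformation.
\end{abstract}
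\maketitle

Quantum interference can confine the eigenstates of a classically chaotic
system to a small part of the energy shell. For conservative systems, what
is known about this effect comes mostly from computations and from
comparisons of time scales. The stadium billiard is a good example. For a
fixed shape almost all of its high eigenstates are equidistributed
\cite{GL}, although there are exceptional sequences for almost every shape
\cite{HAS}. These theorems do not cover the long range of energies in which
a nearly circular stadium is observed to have localized states.

This localization was discovered by Borgonovi, Casati and Li \cite{BCL}.
Casati and Prosen \cite{CP} then identified a regime in which it is
governed by cantori, which block quantum transport when their flux is less
than a Planck cell \cite{GRR}. From classical estimates and numerical
eigenfunctions they concluded that the rescaled localization length is there
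proportional to the deformation and independent of the energy. Prange,
Narevich and Zaitsev \cite{PNZ} constructed formal WKB states for deformed
circles and estimated the same width for nonresonant states. Further
numerical work has dealt with an approximating quantum map \cite{BOR} and
with the statistics of localization measures \cite{BLR}. To our knowledge,
neither localization nor a law for the width has been proved for the
billiard itself.

In this paper we prove localization in the cantori regime and determine the
width and the shape of the peaks which make up the exact eigenstates. We
work directly with the Helmholtz equation, without a quantum map and without
statistical hypotheses. The rescaled width turns out to grow with the
energy.

The billiard is bounded by two unit semicircles and two segments of length
$2\epsilon$. As in \cite{CP} we take the normalized odd-odd Dirichlet
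eigenstates, $(\nabla^2+k_j^2)\Psi_j=0$. Let $p_j(l)$, $l=2,4,\dots$, be the
squared norm of the $\sin l\theta$ component of $\Psi_j$, continued by zero
outside the billiard. (The proof applies equally if $\Psi_j$ is restricted
to the inscribed circle.) The rescaled localization length $\sigma_j$ of
\cite{CP} is the least number of values of $l$ which carry $99\%$ of $p_j$,
divided by $0.725\,k_j$. The {\em perturbative border} is $k\epsilon=1$ and
the {\em cantori border} is $k\epsilon^{3/2}=1$. Between them the states
are predicted in \cite{CP} to fill a range of angular momenta of order
$k\epsilon$, so that $\sigma=c\epsilon$ with $c\approx12$.

We let $k\to\infty$, with any choice of $\epsilon=\epsilon(k)$ such that
\begin{equation}
K:=k\epsilon\to\infty,\qquad x:=k\epsilon^{3/2}\le(\ln k)^{-7}.
\label{regime}
\end{equation}
Notice that $x^2=K^3/k$. Brackets $\ave{\cdot}$ denote the average over the
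states with $k\le k_j<2k$, and ``almost all'' means all but a vanishing
fraction of them. A {\em circle state} is a pair $a=(l_a,\kappa_a)$ with
$l_a$ even and positive and $J_{l_a}(\kappa_a)=0$. We put
\begin{equation}
\lambda_a=\epsilon\sqrt{\kappa_a^2-l_a^2},\qquad W=K\ln^4k,\qquad
N_*=K^2\ln^8k+e^{(\ln k)^{2/3}} .
\end{equation}
Under the sole assumption (\ref{regime}) we shall prove three statements.

(A) There are probability distributions $P_a(l)$ supported in
$|l-l_a|<W/2$, which we call {\em peaks}, and weights $w_{ja}\ge0$ with
$\sum_aw_{ja}\le1$, such that
\begin{equation}
\ave{\sum_l\Big|p_j(l)-\sum_aw_{ja}P_a(l)\Big|}\to0 .
\label{A}
\end{equation}
For each $j$ the peaks with $w_{ja}>0$ have disjoint supports, and there are
at most $N_*$ of them.

(B) Choose $j$ uniformly and then $a$ with probability $w_{ja}$; by
(\ref{A}) the total probability tends to one. Let $\mu_a$ be the
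distribution of $(l-l_a)/(\lambda_a\ln K)$ under $P_a$. Then the random
measure $\mu_a$ converges in law, for the weak topology, to the distribution
$\mu_\xi$ at fixed $\{\xi_i\}$ of
\begin{equation}
Y=2\sum_i\frac{{\cal B}(U_i)}{\xi_i},\qquad
{\cal B}(U)=U^2-U+\frac16 .
\label{Y}
\end{equation}
Here $\{\xi_i\}$ is a Poisson process of density $6/\pi^2$ on the real line,
and the $U_i$ are independent and uniform in $[0,1]$. The mean of $\mu_a$
tends to a Lorentzian. In terms of $l$ this limit reads
\begin{equation}
\frac1\pi\,\frac{\Gamma_a\,dl}{(l-l_a)^2+\Gamma_a^2},\qquad
\Gamma_a=\frac{4}{3\sqrt3\,\pi}\;\epsilon\sqrt{\kappa_a^2-l_a^2}\;
\ln(k\epsilon).
\label{B}
\end{equation}

(C) Almost all eigenstates are localized,
\begin{equation}
\sigma_j\le x^2\ln^{12}k+\epsilon\,k^{o(1)}\to0 .
\label{C1}
\end{equation}
However, they are not localized on the scale $k\epsilon$. For every
$\ell=o(K\ln K)$,
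\begin{equation}
\ave{\max_{l_0}\sum_{|l-l_0|\le\ell}p_j(l)}\to0 .
\label{C2}
\end{equation}
In particular, for any constant $c$, a bounded number of windows of width
$c\,k\epsilon$ holds a vanishing part of a typical eigenstate.

The proof has four steps. We control the small denominators of the circle,
construct approximate eigenstates, show that they account for almost all
exact eigenstates, and compute their statistics.

We fix a small $\beta>0$ and use only circle states with $k\le\kappa<2k$ and
$\beta\le l/\kappa\le1-\beta$, dropping the index $a$ when possible.
Probabilities refer to a uniform choice among these states. The symbols
$\lesssim$, $\asymp$ and $O(\cdot)$ involve constants which may depend on
$\beta$, except in $O(\beta)$. At the end $\beta$ is sent to zero
sufficiently slowly. We also shrink the billiard by the factor
$1+2\epsilon/\pi$. This leaves $p_j$ unchanged, multiplies $k_j$ by
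$1+O(\epsilon)$, and brings the boundary to the form
\begin{equation}
R(\theta)=1+\epsilon V(2\theta)+O(\epsilon^2),\qquad
V(\phi)=\Big|\cos\frac\phi2\Big|-\frac2\pi=\sum_{n\ne0}V_ne^{in\phi},\qquad
V_n=\frac2\pi\frac{(-1)^{n+1}}{4n^2-1}.
\label{R}
\end{equation}

Debye's formulas \cite{DLMF} for the Hankel function $H_\nu=H^{(1)}_\nu$,
whose real part is $J_\nu$, are
\begin{gather}
H_\nu(z)=\sqrt{2/\pi}\,(z^2-\nu^2)^{-1/4}e^{iS-i\pi/4}[1+O(1/z)],\qquad
\frac{H'_\nu(z)}{H_\nu(z)}=i\sqrt{1-\nu^2/z^2}+O(1/z),
\label{debye}\\
S(\nu,z)=\sqrt{z^2-\nu^2}-\nu\arccos(\nu/z).\nonumber
\end{gather}
They are uniform for $\nu/z$ in compact subsets of $(0,1)$. The circle
states are therefore labelled by $l$ and an integer $m$, with
\begin{equation}
S(l,\kappa)=\pi(m-1/4)+O(1/k).
\label{ebk}
\end{equation}
Each occupies a cell of size $2\times\pi$ in the $(l,S)$ plane. Writing
$l=\kappa\cos\alpha$ we have $dl\,dS=\kappa\sin^2\alpha\,d\kappa\,d\alpha$,
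so the number of our circle states is $[1-O(\beta)+o(1)]\,3k^2/16$. The
stadium lies between two circles of radii $1+O(\epsilon)$. By domain
monotonicity and Weyl's law it has $[1+o(1)]\,3k^2/16$ states with
$k\le k_j<2k$, and the rescaling alters a vanishing fraction of this set.
For later use, let $\alpha'$ be the angle of a point chosen uniformly in the
cell of a random circle state. Then $\alpha'=\alpha+O(1/k)$, and the law of
$\alpha'$ converges in total variation to a fixed bounded density.

The first step concerns the small denominators. For $0<|n|\le M:=\beta k/8$
let
\begin{equation}
\psi(n)=S(l+2n,\kappa)-S(l,\kappa)=-2n\alpha'+O(n^2/k),\qquad
d_n=|\sin\psi(n)| .
\label{psi}
\end{equation}
At fixed $l$ the gaps between successive zeros $\kappa$ are $\asymp1$, while
$\partial_\kappa\psi(n)$ has a fixed sign and modulus $\asymp|n|/k$. As $m$
increases, $\psi(n)$ thus moves monotonically, in steps $\asymp|n|/k$,
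through a range $O(|n|)$. At most $O\big(|n|(sk/|n|+1)\big)$ values of $m$
give $d_n\le s$. Summing over $l$,
\begin{equation}
\Prob(d_n\le s)\lesssim s+|n|/k .
\label{small}
\end{equation}
The quantity $b_n=[\,|n|\max(d_n,|n|/k)\,]^{-1}$ therefore has mean
$\lesssim|n|^{-1}\ln k$. By Markov's inequality, all but a fraction
$O(1/\ln k)$ of the circle states satisfy
\begin{equation}
\sum_{0<|n|\le M}b_n\le B:=\ln^3k .
\label{good}
\end{equation}
The estimates of the next step are uniform over these states.

In the second step we put first order perturbation theory into an exponent,
as in Rytov's method for wave propagation \cite{RYT}. Define
\begin{equation}
f=e^G,\qquad G(\phi)=\sum_nG_ne^{in\phi},\qquad
G_n=-\frac{\lambda V_n}{\sin\psi(n)},
\label{G}
\end{equation}
where the sum includes only those $0<|n|\le M$ for which $d_n\ge|n|/k$.
An omitted harmonic with $|n|\le M$ has $n^{-2}=b_n/k$. Hence (\ref{good})
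gives
\begin{equation}
\sum_n|nG_n|\lesssim KB,\qquad \sum_{\rm omitted}|V_n|\lesssim B/k .
\label{sums}
\end{equation}
Let $D=-i\,d/d\phi$ and $G^s=e^{is\psi(D)}G$. We claim that, uniformly in
$\phi$ and $|s|\le1$,
\begin{equation}
G^s(\phi)=i\lambda\,g(\phi-2s\alpha')+o(1),\qquad
g(\phi)=2\sum_{1\le n\le N}\frac{V_n\sin n\phi}{\sin2n\alpha'},
\label{g}
\end{equation}
where $N=c_0(k/B)^{1/3}$ and $c_0$ is a small constant. Indeed, for
$|n|\le N$ condition (\ref{good}) forces
$d_n\ge1/(B|n|)\ge n^2/(c_0^3k)$. None of these harmonics is omitted, and
(\ref{psi}) gives $|\sin2n\alpha'|\ge d_n/2$. Replacing $\psi(n)$ by
$-2n\alpha'$ then changes the $n$th coefficient of $G^s$ by
$O\big(K/(kd_n^2)\big)=O(Kn^2b_n^2/k)$. These changes add up to
$O(KN^2B^2/k)$. By (\ref{sums}) the harmonics $|n|>N$ add up to $O(KB/N)$.
Both errors are $O\big((x^2B^4)^{1/3}\big)=o(1)$, which proves (\ref{g}).
In particular ${\rm Re}\,G^s=o(1)$. In the norm of $L^2(d\phi/2\pi)$ we
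obtain
\begin{equation}
\|f\|=1+o(1),\qquad\|Df\|\lesssim KB .
\label{f}
\end{equation}

Apart from the truncation, $g$ corresponds to the nonresonant WKB phase of
\cite{PNZ}. We have kept the full phase $\psi(n)$ in (\ref{G}) because this
removes the error linear in $G$, including that due to the kink of $V$. It
remains to bound the nonlinear error, although $G$ is large.

Extend $\psi$ to all real $n$ by multiplying $\psi(n)+2\alpha n$ by a fixed
smooth function of $n/M$, equal to one on $[-1,1]$ and supported in
$[-2,2]$. Since $S$ is homogeneous of degree one, $k\psi''$ is a function of
$n/k$ with bounded support and bounded derivatives of every order. Thus
$\psi''(n)=\int e^{iny}\omega(y)dy$ with $\int|\omega|dy\lesssim1/k$, and
\[
\psi(n)=-2\alpha n-\int(e^{iny}-1-iny)\,\frac{\omega(y)}{y^2}\,dy .
\]
Apply the operator $\psi(D)$ in this form to $e^{G^s}$ and to $G^s$. The
first derivatives cancel in the difference, and with
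$\Delta=G^s(\phi+y)-G^s(\phi)$ we find
\begin{equation}
\psi(D)e^{G^s}-e^{G^s}\psi(D)G^s
=-e^{G^s}\int(e^\Delta-1-\Delta)\,\frac{\omega(y)}{y^2}\,dy .
\label{comm}
\end{equation}
Since ${\rm Re}\,\Delta=o(1)$, we have
$|e^\Delta-1-\Delta|\lesssim|\Delta|^2\lesssim(yKB)^2$. So (\ref{comm}) is
uniformly $O(\delta)$, where
\begin{equation}
\delta=K^2B^2/k .
\end{equation}
The $s$ derivative of $e^{-is\psi(D)}e^{G^s}$ is obtained by applying the
unitary operator $-ie^{-is\psi(D)}$ to (\ref{comm}). Integration from $0$ to
$\pm1$ gives $\|e^{\pm i\psi(D)}f-e^{G^{\pm1}}\|\lesssim\delta$. Moreover,
the exponents $i\lambda V+G^{1}$ and $-i\lambda V+G^{-1}$ differ only by
$2i\lambda\sum_{\rm omitted}V_ne^{in\phi}=O(KB/k)$. Therefore
\begin{equation}
\big\|e^{i\lambda V}e^{i\psi(D)}f-e^{-i\lambda V}e^{-i\psi(D)}f\big\|
\lesssim\delta .
\label{match}
\end{equation}

We now show that (\ref{match}) expresses the boundary condition. From the
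Fourier coefficients $f_n$ of $f$ we form an exact solution of
$(\nabla^2+\kappa^2)u=0$ in the plane,
\begin{equation}
u(r,\theta)=\sum_{|n|\le M}f_n\,\frac{J_\nu(\kappa r)}{|H_\nu(\kappa)|}\,
e^{i\nu\theta},\qquad\nu=l+2n .
\label{u}
\end{equation}
For $r=1+O(\epsilon)$ write
\[
\frac{H_\nu(\kappa r)}{|H_\nu(\kappa)|}
=\zeta_n\,e^{i\lambda(r-1)/\epsilon}\chi_n(r),\qquad\chi_n(1)=1 .
\]
By (\ref{debye}), $|\chi_n'|\lesssim|n|+K$. Since $H_l(\kappa)$ is
imaginary, $\zeta_n=\pm ie^{i\psi(n)}+O(1/k)$ with a sign independent of
$n$. Split $u$ according to $J_\nu=(H_\nu+\bar H_\nu)/2$. On the boundary,
the error made by replacing $\chi_n$ by $1$ in the first part is at most
\[
\int_{|r-1|\lesssim\epsilon}
\Big|\sum_{|n|\le M}f_n\zeta_n\chi_n'(r)e^{i\nu\theta}\Big|\,dr .
\]
By Minkowski's inequality, Parseval's identity and (\ref{f}), this has norm
$\lesssim\epsilon KB\le\delta$ in $L^2(d\theta)$. The second part is treated
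in the same way. The remainder in $\zeta_n$ costs $O(1/k)$, the term
$O(\epsilon^2)$ in (\ref{R}) costs $O(k\epsilon^2)$, and restoring the
harmonics $|n|>M$ costs $O(KB/M)$. All these errors are $O(\delta)$. What is
left is $\pm\frac i2e^{il\theta}$ times the function in (\ref{match}), taken
at $\phi=2\theta$. Thus
\begin{equation}
\oint|u|^2\lesssim\delta^2,
\label{bdry}
\end{equation}
where the integral is over the boundary of the stadium. By reflection
symmetry (\ref{bdry}) still holds when $e^{i\nu\theta}$ is replaced by
$\sin\nu\theta$ in (\ref{u}). From now on $u$ denotes this odd-odd function.

To normalize it we use Lommel's integral
\[
\int_0^{r_0}J_\nu(\kappa r)^2r\,dr=\frac{r_0^2}2
\big[J_\nu'(z)^2+(1-\nu^2/z^2)J_\nu(z)^2\big]_{z=\kappa r_0}.
\]
For $r_0=1+O(\epsilon)$ this equals
$|H_\nu(\kappa)|^2[\frac12(1-\nu^2/\kappa^2)+O(\epsilon)]$ by
(\ref{debye}). So the squared norm of $u$ in the stadium is $\asymp1$, and
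only $O(\epsilon)$ of it lies outside the inscribed circle. By (\ref{f}),
only $O(K^2B^2/W^2)=o(1)$ of it lies in $|\nu-l|\ge W/2$. We remove these
two parts, normalize the rest, and call it $v_a$. The peak $P_a$ is defined
as the angular momentum distribution of $v_a$. Since $W=o(k)$,
\begin{equation}
\sum_n\big|P_a(l_a+2n)-|f_n|^2\big|=o(1).
\label{P}
\end{equation}

In the third step we pass to the exact eigenstates. We need a boundary
estimate of the type proved by Barnett and Hassell \cite{BH}, and we recall
the argument to show that it is uniform in $\epsilon$. Let $\Phi$ be a
normalized combination of the $\Psi_j$ with $m\le k_j<m+1$, for any integer
$m\ge0$. It has square integrable second derivatives because the stadium is
convex. With $\hat n$ the outer normal, Rellich's identity gives
\[
\oint(\vec r\cdot\hat n)\,|\partial_{\hat n}\Phi|^2
=2m^2+2\,{\rm Re}\int(\vec r\cdot\nabla\bar\Phi)\,(\nabla^2+m^2)\Phi
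\lesssim(m+1)^2,
\]
because $\nabla\Phi$ and $(\nabla^2+m^2)\Phi$ have norms at most $m+1$ and
$2m+1$. Since $\vec r\cdot\hat n\ge1/2$, duality and (\ref{bdry}) yield
\[
\sum_{m\le k_j<m+1}\Big|\oint u\,\partial_{\hat n}\bar\Psi_j\Big|^2
\lesssim(m+1)^2\delta^2 .
\]
By Green's formula each integral equals
$(\kappa^2-k_j^2)\braket{\Psi_j}{u}$. Using $\kappa+k_j\ge m+1$ and summing
over $m$, we obtain for $0<\tau\le1$
\begin{equation}
\sum_{|k_j-\kappa|>\tau}|\braket{\Psi_j}{u}|^2\lesssim\delta^2/\tau^2 .
\label{line}
\end{equation}

Divide the wavenumber axis into {\em shells} of width $\eta=\delta\ln k$,
and take $\tau=\delta\sqrt{\ln k}$. Since $\eta\to0$, a shell contains at
most one circle state for each $l$, and the two shells at the ends of
$[k,2k)$ may be ignored. Besides the states which violate (\ref{good}), we
discard three groups of circle states. Each is a vanishing fraction of the
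total.

(i) We discard the states within $\tau$ of an end of their shell. Averaging
over the origin of the shells shows that, for some choice of origin, their
fraction is at most $2\tau/\eta\to0$.

(ii) We discard the states whose shell contains another state with angular
momentum $l+2n$, where $0<|2n|<W$. Equation (\ref{ebk}) for the two states
gives $d_n\lesssim\eta$. By (\ref{small}) their fraction is
$\lesssim W(\eta+W/k)\lesssim x^2\ln^{11}k\to0$.

(iii) We discard the states in shells with more than $N_*$ circle states.
To count them we use a theorem of Huang \cite{HU}. Let $F$ be a smooth real
function near a compact set ${\cal C}\subset\mathbb R^2$, with nonzero
Hessian determinant on ${\cal C}$. Then, for $0<s\le1/2$, the number of
integer triples with $1\le q\le Q$, $(n_1/q,n_2/q)\in{\cal C}$ and
$\dist\big(qF(n_1/q,n_2/q),\mathbb Z\big)\le s$ is
\begin{equation}
O\big(sQ^3+Q^2e^{C\sqrt{\ln Q}}\big),
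\label{huang}
\end{equation}
with constants depending only on $F$ and ${\cal C}$. Define $z(t)$ by
$(4/\pi)S(1,z(t))=t$, and put $F(t_1,t_2)=(4/\pi)S(t_2,z(t_1))$. If the
states $(l,m)$ and $(l',m')$ share a shell, then (\ref{ebk}) and homogeneity
give
\[
4m'-1=l\,F\Big(\frac{4m-1}{l},\frac{l'}{l}\Big)+O(\eta).
\]
The arguments lie in the compact set on which $1/z$ and $t_2/z$ belong to
$[\beta/2,1-\beta/2]$. Homogeneity implies $S_{\nu\nu}S_{zz}=S_{\nu z}^2$,
so the Hessian determinant of $F$ is $(4/\pi)^2S_{\nu\nu}S_z\,z''(t_1)$. It
does not vanish, because $S_{\nu\nu}$, $S_z$ and $S_{zz}$ are positive. By
(\ref{huang}) the number of pairs sharing a shell is
\[
\lesssim k^2\big(K^2\ln^7k+e^{C\sqrt{\ln k}}\big)=o(k^2N_*).
\]
Each state of group (iii) belongs to more than $N_*$ such pairs, so the
group has $o(k^2)$ members.

For a retained state $a$ we put $w_{ja}=|\braket{\Psi_j}{v_a}|^2$ if $k_j$
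and $\kappa_a$ lie in the same shell. All other weights are zero. By (ii)
the functions $v_a$ of one shell have disjoint supports in $l$. They are
therefore orthonormal, and $\sum_aw_{ja}\le1$. By (i) and (\ref{line}),
\begin{equation}
\sum_jw_{ja}=1-o(1)
\label{col}
\end{equation}
uniformly over the retained $a$. Summing over $a$ and comparing the numbers
of circle and stadium states, we get
\[
\ave{1-\sum_aw_{ja}}=O(\beta)+o(1).
\]
This way of counting is familiar from the theory of quasimodes \cite{LAZ}.
Now $1-\sum_aw_{ja}$ is the squared distance from $\Psi_j$ to its projection
on the $v_a$ of its shell. The angular momentum distribution of that
projection is exactly $\sum_aw_{ja}P_a$. The sum over $l$ in (\ref{A}) is at
most twice the distance, so (\ref{A}) follows when $\beta\to0$. Together
with (iii) this proves (A). Equation (\ref{col}) also shows that the index
$a$ in (B) is uniformly distributed over the circle states, up to
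$O(\beta)+o(1)$ in total variation.

In the last step we find the statistics of the peaks. The sum which appears
is closely related to the sums of a sawtooth function along a circle
rotation. For those, Cauchy limits and their description by a Poisson
process of small denominators are due to Kesten \cite{KES} and to Dolgopyat,
Fayad and Sarig \cite{DS}, and we follow their strategy.

Put $L=\ln K$ and $\rho=2\alpha'/\pi$. As shown above, we may assume that
$\rho$ has a fixed bounded density on $(0,1)$. Fix $t\ne0$ and let
$y=2t/(\lambda L)$. By (\ref{P}) and (\ref{g}), the characteristic function
of $\mu_a$ at $t$ is
\[
\int f(\phi+y)\bar f(\phi)\frac{d\phi}{2\pi}+o(1)
=\int e^{iZ}\frac{d\phi}{2\pi}+o(1),\qquad
Z=\lambda[g(\phi+y)-g(\phi)] .
\]
After the shift $\phi\to\phi+\pi-y/2$ we have
\begin{equation}
Z=-\frac{2t}{\pi L}\sum_{1\le n\le N}\frac{c_n\cos n\phi}{n\sin\pi n\rho},
\qquad c_n=\frac{4n^2}{4n^2-1}\,\frac{\sin(ny/2)}{ny/2}.
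\label{Z}
\end{equation}
Here $N>K$ by (\ref{regime}). Since $\lambda\asymp K$, we have
$|c_n|\lesssim\min(1,KL/n)$ for all $n$, and $c_n=1+O(n^{-2}+L^{-2})$ for
$n\le K$.

Let $X_n=Ln\dist(n\rho,\mathbb Z)$, so that
\begin{equation}
\Prob(X_n\le s)\lesssim s/(Ln).
\label{X}
\end{equation}
By Parseval's identity, any group of terms of (\ref{Z}) has squared norm
$\lesssim\sum c_n^2/X_n^2$. By (\ref{X}) the mean of $\min(1,c_n^2/X_n^2)$
is $\lesssim|c_n|/(Ln)$. Its sum over $n>K$ is $O(L^{-1}\ln L)$, so the
terms with $n>K$ have a norm which tends to zero in probability. Next fix a
large $T$. Again by (\ref{X}), the terms with $n\le K$ and $X_n>T$ have mean
squared norm $\lesssim\sum_{n\le K}1/(TLn)\lesssim1/T$.

For each remaining $n$ let $p/q$, in lowest terms, be the multiple of $1/n$
nearest to $\rho$. Write $n=hq$ and $\xi=Lq(q\rho-p)$. Then
$X_n=h^2|\xi|\le T$, and the $n$th term of (\ref{Z}) is
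\begin{equation}
-\frac{2t}{\xi}\,\frac{\cos h(q\phi+\pi p)}{\pi^2h^2}\;c_n[1+o(1)] .
\label{term}
\end{equation}
By Legendre's theorem, for large $L$ these fractions are convergents
$p_i/q_i$ of $\rho$. If $A_i$ are the partial quotients of $\rho$, then
$\xi_i=(-1)^iL/[A_{i+1}+O(1)]$.

We use three classical facts about continued fractions \cite{IK}. Under the
Gauss measure the $A_i$ are stationary, with
$\Prob(A_i\ge s)\sim1/(s\ln2)$. If two events depend respectively on the
quotients up to $A_i$ and on those from $A_{i+d}$ on, then their joint
probability is the product of their probabilities times $1+O(\vartheta^d)$,
with a fixed $\vartheta<1$. Finally, $i^{-1}\ln q_i\to\pi^2/(12\ln2)$ almost
surely.

Let $I$ be a finite union of intervals in $[-T,T]$. Each event $\xi_i\in I$
has probability $O(1/L)$, so any prescribed set of $o(L)$ indices may be
ignored. We may thus replace the condition $q_i\le K$ by
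$\sqrt L<i\le12L\ln2/\pi^2$. Over this range the probabilities of the events
$\xi_i\in I$ add up to $6|I|/\pi^2+o(1)$. In any factorial moment of the
number of such events, the sets of indices with a gap less than $\sqrt L$
contribute $O(L^{-1/2})$. For all other sets the probability factorizes up
to $1+o(1)$. Hence the $\xi_i$ converge to the Poisson process of density
$6/\pi^2$. The same limit holds for our density of $\rho$. Indeed, its ratio
to the Gauss density can be approximated in $L^1$ by a function of finitely
many $A_i$, and these are asymptotically independent of the quotients with
$i>\sqrt L$.

The same estimates show that, with probability tending to one, the indices
with $|\xi_i|\le T$ exceed $\sqrt L$ and are more than $\sqrt L$ apart. Since
$q_{i+2}\ge2q_i$, the corresponding $q_i$ and their successive ratios tend
to infinity. No nontrivial combination of them with bounded integer
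coefficients vanishes. Therefore, for uniform $\phi$, the angles
$q_i\phi+\pi p_i$ become independent and uniform modulo $2\pi$. By (\ref{X})
we also have $q_i\le K/L$ with probability tending to one. Since
$\min|\xi_i|$ stays away from zero in probability, every $h$ with
$h^2|\xi_i|\le T$ then occurs in (\ref{term}), and $c_n\to1$ in all these
terms.

Now $\sum_{h\ge1}\cos(2\pi hU)/(\pi h)^2={\cal B}(U)$, and the sign in
(\ref{term}) is absorbed by the symmetry of the Poisson process. So the sum
of the terms (\ref{term}) tends to $tY$, truncated to $h^2|\xi_i|\le T$.
Since $\sum\xi_i^{-2}<\infty$ almost surely, the truncated series converges
to $tY$ in mean square over the $U_i$ as $T\to\infty$. We conclude that the
characteristic function of $\mu_a$ converges in law to that of $\mu_\xi$,
jointly at any finite set of values of $t$. By Campbell's formula its mean
tends to
\begin{equation}
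\exp\Big[-\frac6{\pi^2}\int_0^1\!dU\int_{-\infty}^{\infty}\!d\xi\,
\Big(1-\cos\frac{2t{\cal B}(U)}{\xi}\Big)\Big]
=\exp\Big[-\frac{12|t|}{\pi}\int_0^1|{\cal B}|\,dU\Big]
=\exp\Big[-\frac{4|t|}{3\sqrt3\,\pi}\Big].
\end{equation}
Here we used $\int[1-\cos(s/\xi)]d\xi=\pi|s|$ and
$\int_0^1|{\cal B}|dU=1/(9\sqrt3)$. This is the Lorentzian (\ref{B}).
Convergence of the mean measure makes the random measures $\mu_a$ tight, and
the proof of (B) is complete.

Statement (C) follows. By (A), for almost all $j$ at least $99\%$ of $p_j$
lies on at most $N_*(W/2+1)$ values of $l$. Hence $\sigma_j\le N_*W/k$,
which is (\ref{C1}). Next, $\mu_\xi$ is a convolution of distributions with
densities, so it has no atoms. By (B), the largest mass which $\mu_a$ gives
to an interval of length $o(1)$ therefore tends to zero in the mean. Since
$\lambda_a/K$ is bounded away from zero in probability, (\ref{A}) now gives
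(\ref{C2}).

The derivation shows where the logarithm comes from. Each convergent of the
rotation number $\rho$ displaces the angular momentum by an amount of order
$k\epsilon$ times a partial quotient. The wave resolves only the convergents
with $q\lesssim k\epsilon$, and their number is proportional to
$\ln(k\epsilon)$. The broad distribution of the partial quotients produces
the Lorentzian. It also makes individual peaks differ from each other even
in the limit, as described by (\ref{Y}). In the computations of \cite{CP},
where $k\le12000$, the condition $x<1$ implies $\ln(k\epsilon)<3.2$, so the
logarithm has little room to vary. Our results are asymptotic and are not
meant as a fit to those data. Notice also that the parameter $x$ has entered
without any use of classical fluxes. Up to logarithms, $x^2$ is the ratio of
the line width $\delta$ to the spacing $1/K$ of the levels within one peak.

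Several questions remain open. The number $N_*$ is only an upper bound,
which allows for the mixing of distant peaks with nearly equal energies. It
gives $\sigma_j\le\epsilon k^{o(1)}$ when $k\epsilon=k^{o(1)}$, but we have
not shown that a typical eigenstate has a single peak. The law (\ref{B}) and
the lower bound (\ref{C2}) concern widths in $l$. They do not describe the
fluctuations of $p_j$ between neighbouring values of $l$, on which the count
$\sigma_j$ also depends. Finally, we have not treated the regime $x\gtrsim1$
of dynamical localization.

In summary, we have proved that almost all odd-odd eigenstates of the
stadium are localized in angular momentum throughout the range
(\ref{regime}), although the classical billiard is ergodic for every
$\epsilon>0$. The states are sums of separated peaks with an explicit
limiting law. The rescaled width of these peaks does not stay constant below
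the cantori border. It grows as $\epsilon\ln(k\epsilon)$, with the
coefficient given in (\ref{B}).

\end{document}
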